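# Mixing times for conservative particle systems on the circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider particle systems on a circle of length $N$ with at most one particle per site and arbitrary local conservative moves which preserve the uniform measure. Under a local irreducibility condition, we prove that the mixing time is $N^{3/2}$, up to poly-logarithmic factors, at every density where the second derivative of the average current is non-zero. This establishes a conjecture of Jara for this class. We assume no integrability, no monotonicity and no global convexity of the current. The proof compares the system with the TASEP in a moving frame and bounds the error by the entropy production.

## 1. Introduction

A one-dimensional system with one conserved quantity and a nonlinear current is expected to lie in the KPZ universality class. On a circle of length $N$, it should forget its initial state at times of order $N^{3/2}$, whatever its microscopic rules are. Schmid and Sly proved this for the totally asymmetric simple exclusion process (TASEP). They also recorded a conjecture of Jara [22, Conjecture 1.4]: a conservative system with local interactions and positive density mixes in time $N^{3/2}$, up to poly-logarithmic factors, whenever the second derivative of its average current is non-zero. In this article, we prove the conjecture for locally irreducible finite range exclusion dynamics with uniform stationary distribution.

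Informally, each window of $r$ consecutive sites rearranges its particles at rates which depend on the contents of the window. Particles may jump over each other, several of them may move at once, and their neighbors may speed them up or slow them down.

### 1.1. Model and results

Fix $r\ge2$ and rates $\mathsf c(\sigma,\sigma')\ge0$ for words $\sigma,\sigma'\in\{0,1\}^r$ with the same number $|\sigma|$ of ones. Let $\Omega_{N,k}$ be the set of $\eta\in\{0,1\}^{\mathbb Z_N}$ with $k$ particles. We study the Markov chain $(\eta_t)_{t\ge0}$ with generator
$$L=\sum_{x\in\mathbb Z_N}L_x,\qquad L_xf(\eta)=\sum_{\sigma'}\mathsf c\big(\eta|_{[x,x+r)},\sigma'\big)\big[f(\eta^{x,\sigma'})-f(\eta)\big].$$
Here $\eta^{x,\sigma'}$ equals $\sigma'$ on $[x,x+r)$ and $\eta$ elsewhere. Write $\eta^{x,y}$ for $\eta$ with the values at $x$ and $y$ exchanged. We assume the following for all large $N$.

**(A1)** The uniform distribution $\mu_{N,k}$ on $\Omega_{N,k}$ is stationary for every $k$.

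**(A2)** For some constant $R$, every $\eta$ is joined to $\eta^{x,x+1}$ by at most $R$ steps. Each step changes only sites within distance $R$ of $x$ and has positive rate in at least one of its two directions.

The **average current** at density $p$ is the polynomial
$$j(p)=\sum_{\sigma,\sigma'}p^{|\sigma|}(1-p)^{r-|\sigma|}\,\mathsf c(\sigma,\sigma')\sum_{i=1}^r i(\sigma'_i-\sigma_i).$$
The **$\varepsilon$-mixing time** $t^{N,k}_{\rm mix}(\varepsilon)$ is the first time at which the law of $\eta_t$ is within total variation distance $\varepsilon$ of $\mu_{N,k}$ for every initial state.

**Theorem 1.1.** *Assume (A1) and (A2), and let $\mathcal K$ be a compact subset of $\{p\in(0,1):j''(p)\ne0\}$. There is a constant $C$ such that for every $\varepsilon\in(0,1)$, all large $N$, and all $k$ with $k/N\in\mathcal K$,*
$$N^{3/2}(\log N)^{-C}\le t^{N,k}_{\rm mix}(\varepsilon)\le N^{3/2}(\log N)^{C}.$$

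Since $j(0)=j(1)=0$, the theorem applies at all but finitely many densities unless $j\equiv0$. It covers every irreducible finite range exclusion process with a drift, and more generally the one-dimensional lattice gases of Quastel and Valkó [20]. In one of their examples, a particle at $x$ jumps to the right at rate $3-\eta_{x-1}-\eta_{x+2}$ and to the left at rate $2$. This process is not attractive, and its current $p(1-p)(1-2p)$ is neither convex nor concave. Theorem 1.1 applies to it at every density other than $1/2$.

### 1.2. Related work

The symmetric exclusion process on the circle has cutoff at a time of order $N^2\log N$ [12]. For the asymmetric process, Fill [8] gave an upper bound of order $N^3$, and the Bethe ansatz points to the scale $N^{3/2}$ [10]. Under (A1) and (A2), the logarithmic Sobolev inequality [14] gives an upper bound of order $N^2\log N$.

Schmid and Sly [22] found the exact order for the TASEP, and we use their upper bound as an input. Ferrari and Schmid [7] treated the open ASEP at the triple point. Baik, Liao and Liu [2] constructed the periodic KPZ fixed point for general initial data. Aggarwal, Corwin and Schmid [1] proved that the periodic ASEP converges to it, and listed its mixing time as a further problem. These works use exact solvability or monotone couplings of the model in question. For general lattice gases with $j''\neq0$, Quastel and Valkó [20] bounded the Laplace transformed equilibrium diffusivity between $\lambda^{-1/4}$ and $\lambda^{-1/2}$. To our knowledge, no mixing time bound of smaller order than $N^2$ has appeared for a non-attractive model in this class.

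Several of our tools are borrowed.

- Comparing generators through a sector condition goes back to Varadhan [24] and Sethuraman [23]. It was used to compare finite range exclusion processes with the TASEP by Quastel and Valkó [19] and by Quastel and Sarkar [18]. There, the current is an exact multiple of that of the TASEP.
- Doubling the size of blocks follows Gonçalves and Jara [9].
- The variational formula (3.1) is a form of Seppäläinen's [21].
- Our count of disjoint geodesics adapts an argument of Basu, Hoffman and Sly [4].

### 1.3. Outline of the paper

Section 2 shows that steep slopes of the height function force the system to produce entropy. Section 3 collects estimates for the TASEP, including a pointwise bound on its transition probabilities before the mixing time. Section 4 contains the comparison with the TASEP. A moving frame removes the affine part of the difference of the two currents, and a multi-scale decomposition handles the cubic remainder. The upper bound in Theorem 1.1 is proved in Section 5, and the lower bound in Section 6.

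### 1.4. Open problems

We do not remove the logarithms, and so we do not decide whether cutoff occurs. We expect the exact order $N^{3/2}$ and no cutoff. Jara's conjecture also remains open for other stationary distributions, such as finite range Gibbs measures.

## 2. Entropy production and steep slopes

### 2.1. Notation and basic estimates

Throughout, $\rho=k/N\in\mathcal K$, $\mu=\mu_{N,k}$ and $\Lambda=\log N$. After reflecting the circle and rescaling time, we may assume $j''(\rho)=-2$. This is the value for the TASEP, whose current is $p(1-p)$.

Constants $c,C$ depend only on the rates and on $\mathcal K$. We write $a\lesssim b$ for $a\le\Lambda^Cb$. A quantity is **negligible**, and denoted by $\mathsf n$, if it is $O(N^{-A})$ for every $A$. An event holds **with overwhelming probability** (w.o.p.) if its complement has negligible probability.

Let $\langle f,g\rangle=\sum_\eta\mu(\eta)f(\eta)g(\eta)$ and $\langle f\rangle=\langle f,1\rangle$. Let $\|\cdot\|$ and $\|\cdot\|_1$ be the norms of $L^2(\mu)$ and $L^1(\mu)$. Densities with respect to $\mu$ evolve by the forward equation $\partial_tf_t=L^*f_t$.

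The **height function** of $\eta$ is defined up to a constant by $h(x+1)-h(x)=\eta_x-\rho$. It is $N$-periodic. We set
$$\mathcal R_\ell(\Theta)=\Big\{\eta:\ |h(x+w)-h(x)|\le\Theta\big(\sqrt\ell+w/\sqrt\ell\big)\text{ for all }x\text{ and all }w\ge0\Big\}.$$

Let $\nabla_{x,y}g(\eta)=g(\eta^{x,y})-g(\eta)$. For an interval $I$, let $E_I$ average over all rearrangements of the particles in $I$, and put $\mathcal D_I(g)=\sum_{\{x,x+1\}\subseteq I}\|\nabla_{x,x+1}g\|^2$. We write $\mathcal D$ when $I$ is the whole circle. The spectral gap of the symmetric exclusion process [17], and the decomposition of a transposition into adjacent ones, give
$$\|g-E_Ig\|^2\le C|I|^2\mathcal D_I(g),\qquad\|\nabla_{x,y}g\|^2\le C|I|\,\mathcal D_I(g)\quad(x,y\in I).\tag{2.1}$$

Let $\mathrm{Ent}(f)=\langle f\log f\rangle$. By (A1), (A2) and the inequality $a\log(a/b)-a+b\ge(\sqrt a-\sqrt b)^2$, every non-negative solution of the forward equation satisfies
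$$-\tfrac{d}{dt}\mathrm{Ent}(f_t)\ge c\,\mathcal D(\sqrt{f_t}).\tag{2.2}$$

Suppose that for each interval $I$ of a given length $n\lesssim1$, we have an event $B_I$ with $E_I1_{B_I}\le\mathsf n$. Since $f\le2(E_I\sqrt f)^2+2(\sqrt f-E_I\sqrt f)^2$, every probability density $f$ satisfies
$$\langle f,1_{\bigcup_IB_I}\rangle\lesssim\mathcal D(\sqrt f)+\mathsf n.\tag{2.3}$$

**Lemma 2.1.** *There is a function $\gamma$ such that $L_x^*1=\gamma_{x+1}-\gamma_x$, where $\gamma_x=\gamma(\eta|_{[x,x+r-1)})$. If $\sum_dg_dp^d$ is the mean of $\gamma$ under the Bernoulli-$p$ product measure, then $j(p)=p(1-p)\sum_dd\,g_dp^{d-1}$.*

*Proof.* View $L_0^*1$ as a function on the edges of the de Bruijn graph of words of length $r-1$. By (A1), it sums to zero along all long closed walks, and hence along all closed walks. It is therefore a gradient. Let $\psi=\sum_{0\le y<r}y\eta_y$. Under the product measure,
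$$j(p)=\mathbb E[L_0\psi]=\mathbb E[(\gamma_1-\gamma_0)\psi]=\sum_y\mathrm{Cov}(\gamma_0,\eta_y)=p(1-p)\,\partial_p\mathbb E[\gamma].\qquad\square$$

### 2.2. Steep slopes produce entropy

While the system produces little entropy, its smoothed height function is close to a classical solution of a Hamilton–Jacobi equation. A periodic solution with a non-zero slope cannot remain classical for long. The next proposition quantifies this.

**Proposition 2.2.** *Fix $A>0$, and let $1\le\ell\le\Lambda^A$. If $\eta_0$ has a density $f_0$ with $\mathrm{Ent}(f_0)\le H$, where $H\ge1$, then*
$$\int_0^{2N^2}\mathbb P\big(\eta_t\notin\mathcal R_\ell(\Lambda)\big)\,dt\lesssim H,$$
*with an exponent depending on $A$.*

*Proof.* Put $\epsilon=\Lambda^{-2}\ell^{-1/2}$, $\tau=\Lambda^4\epsilon^{-4}$ and $n=\lceil\tau^2\rceil$. Let $h_t(x)$ decrease by the net number of particles crossing from $x-1$ to $x$, and interpolate linearly in $x$. The drift of $h_t(x)$ is $-W_x$, where $W_x$ is a local function with Bernoulli-$p$ mean $j(p)$.

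Let $B$ be the event that for some interval $I$ of length $n$, the average of $W_x$ over $I$ differs from $j(\text{density of }I)$ by more than $\epsilon^2/20$. Given the number of particles in $I$, such a deviation has negligible probability. To see this, compare with the product measure of the same density, at the cost of a factor $n+1$, and use the Azuma–Hoeffding inequality. By (2.2) and (2.3),
$$\int_0^{3N^2}\mathbb P(\eta_t\in B)\,dt\lesssim H.\tag{2.4}$$

Let $\hat h(x,t)$ be the average of $h_s(y)$ over $(y,s)\in[x,x+n]\times[t,t+\tau]$. W.o.p., in every time interval of length $\tau$ in $[0,3N^2]$, each height changes by at most $C\tau$ and its martingale part changes by at most $\Lambda\sqrt\tau$. We work on this event. Then $|\hat h-h|\le Cn$, and
$$e(t):=\max_x\big|\partial_t\hat h+j(\rho+\partial_x\hat h)\big|\le\frac{\epsilon^2}{12}+\frac C\tau\int_t^{t+\tau}1_B(\eta_s)\,ds.$$

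For $b>0$ in the first line and $b>\epsilon$ in the second, define
$$\Phi_b=\max_{x,\,w\ge0}\big\{\hat h(x)-\hat h(x-w)-bw\big\},$$
$$\Psi_b=\max_{x,\,w_1,w_2\ge0}\Big\{\hat h(x)-\tfrac12\hat h(x-w_1)-\tfrac12\hat h(x-w_2)-\tfrac{b+\epsilon}2w_1-\tfrac{b-\epsilon}2w_2\Big\}.$$
We have $0\le\Phi_b\le\Psi_b\le\Phi_{b-\epsilon}$. Both functions are Lipschitz in $t$, and at almost every $t$ their derivatives can be computed at any maximizer.

If $\Phi_b>0$, then $\partial_x\hat h=b$ at both maximizing points. Hence $|\Phi_b'|\le2e$ almost everywhere. If $\Psi_b>\frac12\Phi_{b-\epsilon}$, then $w_1,w_2>0$ at a maximizer, and the slopes at the three points are $b$, $b+\epsilon$ and $b-\epsilon$. For $b=o(1)$, this gives
$$\Psi_b'\le\tfrac12j(\rho+b+\epsilon)+\tfrac12j(\rho+b-\epsilon)-j(\rho+b)+2e\le-\epsilon^2/2+2e.$$

For $2\le i\le2\Lambda$, set $F_i=(\Psi_{i\epsilon}-\frac12\Phi_{(i-1)\epsilon})_+$. Then $F_i'\le-\epsilon^2/2+3e$ whenever $F_i>0$, and so
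$$\frac{\epsilon^2}4\int_0^{2N^2}1_{\{F_i(t)>0\}}\,dt\le\Phi_\epsilon(0)+C\int_0^{3N^2}1_B(\eta_t)\,dt.$$
By Hoeffding's inequality, the version of $\Phi_\epsilon$ defined with $h$ in place of $\hat h$ satisfies $\langle e^{\epsilon\Phi_\epsilon}\rangle\le N^2$. The entropy inequality therefore bounds the mean of $\Phi_\epsilon(0)$ by $Cn+(H+2\Lambda)/\epsilon\lesssim H$. With (2.4), the expected time during which some $F_i$ is positive is $\lesssim H$.

When all $F_i$ vanish, we have $\Phi_{i\epsilon}\le\frac12\Phi_{(i-1)\epsilon}$ for each $i$. Since $\Phi_\epsilon\le N$, this yields $\Phi_{2\Lambda\epsilon}\le1$. The same argument applies to $\hat h(-x,t)$. Thus, outside a set of times of expected measure $\lesssim H$,
$$|h(x+w)-h(x)|\le w/\sqrt\ell+Cn\quad\text{for all }x,w.$$
In particular, all intervals of length at least $n'=\lceil Cn\sqrt\ell\rceil$ have density within $2/\sqrt\ell$ of $\rho$.

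Finally, apply (2.3) to the event that some block of length $n'$ has a subinterval, of length $w$ say, whose particle number differs from $w$ times the block density by more than $\Lambda\sqrt w$. Off this event, $|h(x+w)-h(x)|\le2w/\sqrt\ell+\Lambda\sqrt w$ for all $x,w$, which implies $\eta\in\mathcal R_\ell(\Lambda)$. $\square$

## 3. The TASEP on the circle as a first passage model

In this section, we prove two facts about the TASEP. It flattens corners of the height function, and it quickly randomizes the small scales of a regular configuration. We write $\mathcal T$ for its generator, $S_t$ for its semigroup and $\zeta$ for its configurations. We fix
$$K=\Lambda^7,\qquad\Theta_1=2K\Lambda^2,\qquad v=1-2\rho.$$

### 3.1. Passage times in periodic environments

Attach rate one Poisson clocks to the sites of $\mathbb Z_N$ and extend them periodically to $\mathbb Z$. When the clock at $x$ rings, replace $h(x)$ by $\max\{h(x-1)-\rho,\ h(x+1)-1+\rho\}$. This runs the TASEP from all initial states at once.

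A **path** is a piecewise constant trajectory in $\mathbb Z$ which is never at a site when the clock of that site rings. Let $D_{s,t}(y,x)$ be the minimal number of nearest neighbor steps of a path from $(y,s)$ to $(x,t)$, where several steps may be taken at once. The **excess** of such a path is its number of steps minus $v(x-y)+2\rho(1-\rho)(t-s)$. Let $\mathrm{Ex}_{s,t}(y,x)$ be the minimal excess. Induction over the rings gives
$$h_t(x)=\max_{y\in\mathbb Z}\Big\{h_0(y)-\tfrac12\mathrm{Ex}_{0,t}(y,x)\Big\}-\rho(1-\rho)t.\tag{3.1}$$
In particular, the evolution is monotone and does not increase the supremum distance between height functions.

Let $\bar D_t(x)=t/2+x^2/(2t)$ for $|x|\le t$, and $\bar D_t(x)=|x|$ otherwise. The corresponding excess is $(x-vt)^2/(2t)$ for $|x|\le t$. Define
$$\mathrm{Err}([s,t])=\sup_{x,y}|D_{s,t}(y,x)-\bar D_{t-s}(x-y)|.$$

When the clocks on $\mathbb Z$ are independent, $D_{0,t}(0,x)=|x|+2J$, where $J$ is a current of the TASEP with step initial data. We have $\mathbb P(J\ge b)=\mathbb P(\mathsf G(|x|+b,b)\le t)$, where $\mathsf G(a,b)$ is the last passage time of an $a\times b$ rectangle with independent Exponential-1 weights. We use two known results.

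First, by [13] (see also [22, Lemma 3.1]), for $a\ge b\ge1$ and $z>0$,
$$\mathbb P\Big(|\mathsf G(a,b)-(\sqrt a+\sqrt b)^2|\ge z\,a^{1/2}b^{-1/6}\Big)\le Ce^{-cz}.\tag{3.2}$$

Second, when $b\to\infty$ and $a/b$ has a finite positive limit, the rescaled variable $\mathsf G(a,b)-(\sqrt a+\sqrt b)^2$ converges to the GUE Tracy–Widom law [6, 11], whose mean is negative [3, Lemma A.4]. Together with (3.2), this shows that for independent clocks, large $t$, and $x/t$ in a compact subset of $(-1,1)$,
$$\mathbb E[D_{0,t}(0,x)]\ge\bar D_t(x)+ct^{1/3}.\tag{3.3}$$

**Lemma 3.1.** *Let $1\le\ell\le N/K^2$ and $\tau=\ell^{3/2}$. W.o.p., $\mathrm{Err}(J)\le K\sqrt\ell$ for all intervals $J\subseteq[0,N^2]$ of length at most $\tau$. Moreover,*
$$\mathbb E\exp\big(\mathrm{Err}([0,\tau])/(K\sqrt\ell)\big)\le C.$$

*Proof.* We start with independent clocks. The function $b\mapsto(\sqrt{|x|+b}+\sqrt b)^2$ is concave with derivative at least $((|x|+b)/b)^{1/2}$. For $|x|\le t$, it equals $t$ at $b=(\bar D_t(x)-|x|)/2$. Hence (3.2) gives, w.o.p.,
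$$|D_{0,t}(0,x)-\bar D_t(x)|\le\Lambda^5(1+t)^{1/3}.\tag{3.4}$$
The passage time grows with the time interval. Also, $D_{s,t}(y,x)-|x-y|$ is non-negative and does not increase as $x$ moves away from $y$. A union bound therefore makes (3.4), with an extra constant factor, uniform over all endpoints and all starting points in a region of polynomial size. The same reduction applies to periodic clocks, so it suffices to treat one pair of points with $|x|\le t\le2\tau$.

The periodic passage time stochastically dominates the independent one, by an argument of McDiarmid [16]. Discretize time into slots, and make the clocks independent for one slot and one residue class modulo $N$ at a time. A path uses one site per slot. So, given all other variables, the event $\{D\le d\}$ is either determined, or states that some site of a certain set in this class does not ring. Independence can only increase its probability. Letting the slot length tend to zero gives the claim, and with it the lower bound on $D$.

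For the upper bound, consider independent clocks. If $(z,s)$ is at distance $w$ from the segment joining $(0,0)$ to $(x,t)$, then
$$\bar D_s(z)+\bar D_{t-s}(x-z)-\bar D_t(x)\ge\tfrac12\min(w^2/t,w).$$
By (3.4), w.o.p. a geodesic stays within distance $N/3$ of this segment. In this tube, periodic and independent clocks have the same law. This proves the first claim, with $K_0=C\Lambda^5$ in place of $K$.

For the second claim, note that $\mathrm{Err}(J\cup J')\le\mathrm{Err}(J)+\mathrm{Err}(J')+1$ for adjacent intervals. Split $[0,\tau]$ dyadically down to a length in $[1,2)$. Call a dyadic interval $J$ bad if $\mathrm{Err}(J)>K_0|J|^{1/3}$, which has negligible probability. Subdividing bad intervals gives
$$\mathrm{Err}([0,\tau])\le2K_0\sqrt\ell\,\big(1+\#\{\text{bad intervals}\}\big)+\sum_{J\text{ bad, on the last level}}\mathrm{Err}(J).$$
On the last level, $\mathrm{Err}(J)$ is at most $2$ plus twice the largest number of rings of one clock. Hence $\mathbb Ee^{\mathrm{Err}(J)}\le CN$, and $\mathbb E[e^{\mathrm{Err}(J)/2};J\text{ bad}]$ is negligible. Intervals on one level are independent, so Hölder's inequality over the $O(\Lambda)$ levels completes the proof. $\square$

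### 3.2. Decay of corners

For $\epsilon\ge1/N$, we measure concave corners by
$$V_{x,w}(h)=2h(x)-h(x+w)-h(x-w)-\epsilon w,\qquad V(h)=\max_{x,\,w\ge0}V_{x,w}(h).$$
The maximum is non-negative and is attained with $w<N$. It controls all increments:
$$|h(x+w)-h(x)|\le V(h)+2\epsilon\Lambda w.\tag{3.5}$$
Indeed, extending an interval of length $w$ to the right to length $2w$ lowers the average slope by at most $(V+\epsilon w)/(2w)$. Extending it to the left raises the slope by at most the same amount. After $\lceil2\log_2N\rceil$ doublings, the slope is at most $1/N$ in absolute value.

**Lemma 3.2.** *For all $t$, we have $V(h_t)\le V(h_0)+2\,\mathrm{Err}([0,t])$. If $\epsilon t\ge1$, then*
$$V(h_t)\le\big(V(h_0)-\epsilon^2t/4\big)_++2\,\mathrm{Err}([0,t]).\tag{3.6}$$
*Consequently, for $1\le\ell\le N/K^2$, a TASEP started in $\mathcal R_\ell(\Theta_1)$ stays w.o.p. in $\mathcal R_\ell(4\Lambda\Theta_1)$ up to time $N^2$.*

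*Proof.* Let $y$ be a maximizer in (3.1) for $x$, and let $0\le u\le w$. Bound $h_t(x\pm w)$ from below using the points $y\pm(w-u)$. Since $\bar D_t''\le1/t$,
$$V_{x,w}(h_t)\le V_{y,w-u}(h_0)-\epsilon u+u^2/(2t)+2\,\mathrm{Err}([0,t]).$$
Take $u=0$ for the first claim. For (3.6), take $u=\min(w,\lfloor\epsilon t\rfloor)$ and note that $V_{y,0}=0$.

For the last claim, let $\epsilon=2\Theta_1/\sqrt\ell$, so that $V(h_0)\le2\Theta_1\sqrt\ell$. Apply the two bounds on consecutive time intervals of length $\ell^{3/2}$. By Lemma 3.1, $V(h_t)\le(2\Theta_1+4K)\sqrt\ell$ at all times, and (3.5) concludes. $\square$

### 3.3. An upper bound on the transition probabilities

For a power of two $\ell$, let $\mathcal R^*_\ell$ be the intersection of the sets $\mathcal R_{\ell'}(\Theta_1)$ over all powers of two $1\le\ell'\le\ell$. On this set, $|h(x+w)-h(x)|\le3\Theta_1\sqrt w$ for $w\le\ell$.

**Proposition 3.3.** *There is a constant $C_1\ge14$ with the following property. Let $\Lambda^{C_1}\le\ell\le N\Lambda^{-C_1}$ be a power of two, $t=\ell^{3/2}$, and $\zeta_0\in\mathcal R_\ell^*$. After removing an event of negligible probability, the law of $\zeta_t$ has density at most $\exp(\Lambda^{C_1}N/\ell)$. Moreover, w.o.p.,*
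$$\max_x\big|h_t(x)+\rho(1-\rho)t-h_0(\lfloor x-vt\rfloor)\big|\lesssim\sqrt\ell.\tag{3.7}$$

Call $y$ a **root** if it is the leftmost maximizer in (3.1) for some $x$. We show that there are few roots, and that many other initial states then lead to the same final state.

*Proof.* **Step 1: localization.** Work on the event of Lemma 3.1. For a maximizer $y$ and $w=|x-y-vt|$, comparison with the point $\lfloor x-vt\rfloor$ gives
$$c\min(w^2/t,w)\le CK\sqrt\ell+C\Theta_1(\sqrt\ell+w/\sqrt\ell).$$
Hence $w\lesssim\ell$, and (3.7) follows. A geodesic from $y$ to $x$ then has excess at most some $E\lesssim\sqrt\ell$. Applying Lemma 3.1 at intermediate times, it stays within a distance $\lesssim\ell$ of the line of slope $v$ through $(y,0)$.

For each root, choose a geodesic to a corresponding $x$ which takes no steps at ring times. If two of these met or crossed, we could exchange their tails, and the larger root would not be leftmost. So they are disjoint and ordered.

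**Step 2: w.o.p., the number of roots in one period is $\lesssim N/\ell$.** Consider the roots in an interval of length $\ell$. Their geodesics lie in a strip of width $\lesssim\ell$. For large $C_1$, this width is less than $N$, so we may take the clocks to be independent.

Cut $[0,t]$ into $M$ slabs of duration $s=t/M$, where $M$ is a large power of $\Lambda$. Let $s'=s/(K\Lambda)^3$. At each of the $M+1$ cutting times, divide the strip into $Z\lesssim1$ cells of length about $s'^{2/3}$.

Fix a sequence of cells, one for each cutting time. Let $\xi_i$ be the minimal excess between the two chosen cells of slab $i$. The $\xi_i$ are independent, and (3.4) gives $\mathrm{Var}(\xi_i)\le CK^2s^{2/3}$. To bound the mean, choose a point at time $s'$ before the first cell and a point at time $s'$ after the second, both in direction $v$. By (3.4), they can be joined to all points of the respective cells with excess at most $CKs'^{1/3}=o(s^{1/3})$. The direction between them is $v+o(1)$. So (3.3) and subadditivity give $\mathbb E\xi_i\ge cs^{1/3}$.

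Thus $\sum_i\xi_i$ has mean at least $cM^{2/3}\sqrt\ell$ and standard deviation at most $CKM^{1/6}\sqrt\ell$. For large $M$, Chebyshev's inequality shows that with probability at least $1/2$, no path through the chosen cells has excess at most $E$.

By the BK inequality [5], applied after discretizing time into slots, the probability of $n$ disjoint such paths is at most $2^{-n}$. There are at most $Z^{M+1}$ sequences of cells. So for some $n\lesssim1$, w.o.p. no sequence carries $n$ of our geodesics. Ordered paths use at most $(M+1)Z$ different sequences. Hence the interval contains at most $n(M+1)Z\lesssim1$ roots.

**Step 3: paths below $h_0$.** Let $\mathcal C\subseteq\mathbb Z_N$ be a set whose gaps have length at most $\ell$. Let $A_{\mathcal C}$ be the set of configurations with a height function $h'\le h_0$ satisfying $h'=h_0$ on $\mathcal C$. We claim that
$$\mu(A_{\mathcal C})\ge\exp(-\Lambda^C|\mathcal C|).\tag{3.8}$$
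It suffices to obtain a probability $\exp(-\Lambda^C)$ in each gap under the Bernoulli-$\rho$ product measure.

Let $K'=20\Theta_1$ and $z_0=\lceil K'^3\rceil$. In a gap of length $w\le3z_0$, take $h'=h_0$. In a longer gap, mark the points at distances $z=2^iz_0\le w/3$ from either end, and prescribe $h'=h_0-\lceil K'\sqrt z\rceil$ there. Each of these $O(\Lambda)$ prescriptions has probability at least $N^{-1}e^{-CK'^2}$.

Between consecutive marked points, $h_0$ is within $12\Theta_1\sqrt z$ of its chord, where $z$ is the smaller of their two distances. The bridge $h'$ is within $\Lambda\sqrt z$ of its chord with probability at least $1/2$, and it then stays below $h_0$. On the two end pieces, take the lowest path with the prescribed endpoints, which has probability at least $c^{z_0}$. This proves (3.8).

**Step 4: conclusion.** Let $\mathcal C^*$ be the union of the roots and a fixed grid of mesh at most $\ell$. On the event $\{\mathcal C^*=\mathcal C\}$, formula (3.1) shows that every initial state in $A_{\mathcal C}$ leads to the same $\zeta_t$ as $\zeta_0$ does. Since $\mu$ is stationary, for every $\xi\in\Omega_{N,k}$,
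$$\mathbb P(\zeta_t=\xi,\ \mathcal C^*=\mathcal C)\,\mu(A_{\mathcal C})\le\mu(\xi).$$
Sum this over all $\mathcal C$ with $|\mathcal C|\lesssim N/\ell$, and use Step 2 and (3.8). $\square$

## 4. Comparison with the TASEP

Choose $v_1,v_2\in\mathbb R$ such that
$$j(p)-v_1p+v_2-p(1-p)=O(|p-\rho|^3).\tag{4.1}$$
The affine part is removed by translating the graph of the height function with velocity $(v_1,v_2)$. This requires translations by non-integer vectors which preserve $\mu$. We construct them first, and treat the cubic remainder afterwards. Throughout, $m=\lceil\Lambda^4\rceil$ and $c_0=\frac12\min(\rho,1-\rho)$.

### 4.1. A moving frame

Let $b(\sigma,a)=\sigma!/(a!\,(\sigma-a)!)$, where factorials of real numbers are defined by the Gamma function. Let $\tilde b$ be $b$ times a smooth cutoff, which equals one for $|a/\sigma-\rho|\le c_0/2$ and zero for $|a/\sigma-\rho|\ge c_0$. With $g_d$ from Lemma 2.1 and the falling factorial $(a)_d$, define
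$$G^L(\sigma,a)=\sum_dg_d\frac{(a)_d}{(\sigma)_d},\qquad\vartheta(\sigma,a)=(v_1\partial_\sigma+v_2\partial_a)\log b(\sigma,a).$$
For integer arguments, $G^L(\sigma,a)$ is the mean of $\gamma$ in a block of $\sigma$ sites with $a$ particles. Also for integer arguments, with $\mathsf h_n$ the harmonic numbers,
$$\vartheta(\sigma,a)=(v_1-v_2)(\mathsf h_\sigma-\mathsf h_{\sigma-a})+v_2(\mathsf h_\sigma-\mathsf h_a).\tag{4.2}$$

**Lemma 4.1.** *Let $\sigma_1,\sigma_2=m+O(m^{2/3})$, $\sigma=\sigma_1+\sigma_2$, and $n,u\in\mathbb R$. Whenever the sum below is non-zero,*
$$\sum_{a\in\mathbb Z+u}\tilde b(\sigma_1,a)\,\tilde b(\sigma_2,n-a)\le(1+\mathsf n)\,b(\sigma,n).$$
*If $|n/\sigma-\rho|\le c_0/4$, the two sides agree up to a factor $1+\mathsf n$. In this case, let $a$ be drawn proportionally to the summands. Then $|a-n/2|\le m^{3/4}$ w.o.p., and*
$$\mathbb E\,G(\sigma_1,a)=G(\sigma,n)+\mathsf n\qquad\text{for }G\in\{G^L,\vartheta\}.\tag{4.3}$$
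*Equation (4.3) also holds for integers $m/2\le\sigma_1\le\sigma\le N$ and $n$ with $|n/\sigma-\rho|\le c_0$, when $a$ is hypergeometric.*

*Proof.* Cauchy's beta integral states that $b(\sigma,a)=\frac1{2\pi}\int_{-\pi}^\pi(1+e^{i\theta})^\sigma e^{-ia\theta}d\theta$. Parseval's identity then gives Dougall's form of Vandermonde's identity,
$$\sum_{a\in\mathbb Z+u}b(\sigma_1,a)\,b(\sigma_2,n-a)=b(\sigma,n).$$
For $a=n/2-x$, the ratio of the term at $a-1$ to the term at $a$ is
$$\frac{n/2-x}{n/2+x+1}\cdot\frac{\sigma_2-n/2-x}{\sigma_1-n/2+x+1}.$$
For $x\ge|\sigma_1-\sigma_2|$, the second factor has modulus at most one, and the first has modulus at most $\exp(-c\min(x/m,m/x))$. The other tail is symmetric. So the terms with $|a-n/2|>m^{3/4}$ have total modulus at most $e^{-c\sqrt m}$ times a central term, and the central terms are positive. This proves the claims before (4.3).

For $G^L$, use $b(\sigma,a)(a)_d/(\sigma)_d=b(\sigma-d,a-d)$. For $\vartheta$, consider the ratio of the truncated sum to $b(\sigma,n)$. It equals $1+\mathsf n$ on a unit neighborhood of the parameters and has bounded second derivatives, so its first derivatives are negligible. Differentiating in $(\sigma_1,n,u)$ in the direction $(v_1,v_2,v_2)$ gives (4.3).

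In the hypergeometric case, remove one random site at a time. This preserves the mean of $G^L$. By (4.2), it also preserves the mean of $\vartheta$ unless the block is empty or full, which has negligible probability. $\square$

Fix an $N$-periodic sequence of integers $x_i$ with $x_{i+1}-x_i\in\{2m,2m+1\}$. Represent a configuration by the lattice path in $\mathbb Z^2$ whose increment over $[x,x+1]$ is the occupation of $x$. At time $t$, a **triple** $(\eta,Q,\zeta)$ consists of:

- the path of a configuration $\eta$, on which we mark the points $P_i$ with first coordinate $x_i$;
- the path of a configuration $\zeta$, translated by $t(v_1,v_2)$;
- a periodic sequence of vertices $Q_i=(y_i,z_i)$ of the translated path.

Triples which differ by a common vertical integer shift are identified. Let $\mathsf g(y)$ be $(\pi m)^{-1/2}e^{-y^2/m}$, smoothly cut off between $|y|=m^{2/3}/2$ and $|y|=m^{2/3}$. We give a triple the weight
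$$\Pi_t(\eta,Q,\zeta)=\frac1{|\Omega_{N,k}|}\prod_i\mathsf g(y_i-x_i-m)\,\frac{\tilde b(Q_i-P_i)\,\tilde b(P_{i+1}-Q_i)}{b(P_{i+1}-P_i)\,b(Q_{i+1}-Q_i)},$$
where the product runs over one period. Write $\Pi_t[\,\cdot\,]$ for the sum against this weight. Define the positive operator $U_t$ by $\langle f,U_t\phi\rangle=\Pi_t[f(\eta)\phi(\zeta)]$.

By Lemma 4.1 and Poisson summation for $\mathsf g$, we have $U_t1\le1+\mathsf n$ and $U_t^*1\le1+\mathsf n$. In every triple of positive weight, the two height functions are within $Cm$ of each other, up to a translation and an additive constant.

Call a configuration **good** if $|h(x+w)-h(x)|\le C\Lambda^{-1/2}(m+w)$ for all $x,w$. Lemma 4.1 gives two descriptions of $\Pi_t$. Each is correct up to a factor $1+\mathsf n$ in the weight of every outcome.

- **Forward sampling.** Given a good $\eta$, choose the $y_i$ independently with weights $\mathsf g$. Then choose the $z_i$ independently with weights $\tilde b(Q_i-P_i)\tilde b(P_{i+1}-Q_i)$. Finally, join consecutive points $Q_i$ by independent uniform lattice paths.
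- **Backward sampling.** Given a good $\zeta$, choose the $y_i$ in the same way, which determines the $Q_i$. Then choose the $P_i$ independently with weights $\tilde b(P_i-Q_{i-1})\tilde b(Q_i-P_i)$. Finally, join them by independent uniform lattice paths.

A function $f\ge0$ with $\langle f\rangle\le2$ is **flat** if its mass outside the good configurations is negligible. The operators $U_t$, $U_t^*$ and $E_I$ with $m\le|I|\le Cm$ preserve flatness, at the cost of increasing the constant in the definition of good. So does running the process for time at most one. We only compose a bounded number of these operations, and we suppress the constant.

### 4.2. The evolution in the moving frame

Write $n_I$ for the number of particles in $I$. For a function $q$ on $\{0,\dots,\ell-1\}$, define the long jump operator with signed rates
$$A^q=\sum_xA^q_x,\qquad A_x^q\phi=\ell^{-1}q(n_{(x,x+\ell)})\,\zeta_x(1-\zeta_{x+\ell})\,\nabla_{x,x+\ell}\phi.$$
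If $q(n)=\ell\,(F(n+1)-F(n))$, then
$$(A_x^q)^*1=F(n_{[x+1,x+1+\ell)})-F(n_{[x,x+\ell)}).\tag{4.4}$$
From now on, we set
$$G=G^L-\vartheta-a/\sigma,\qquad q^0_\ell(n)=\ell\,\big(G(\ell,n+1)-G(\ell,n)\big),$$
and we let $\ell_0$ be the power of two in $[m,2m)$.

Call $\phi$ **admissible** if $\|\phi\|_\infty\le N^2$ and $|\nabla_{x,y}\phi|\le1$ for all $x,y$. Let $\Gamma(\phi)=\sum_x\zeta_x(1-\zeta_{x+1})(\nabla_{x,x+1}\phi)^2$. For admissible $\phi$ and $f\ge0$, comparing the values of $f$ at the two ends of a jump gives
$$\sum_x\langle f,(\nabla_{x,x+1}\phi)^2\rangle\le3\langle f,\Gamma(\phi)\rangle+2\mathcal D(\sqrt f).\tag{4.5}$$

**Proposition 4.2.** *Let $f=f_t$ be a flat solution of the forward equation, and let $\tilde f=U_t^*f_t$. Then*
$$\mathcal D\big(\sqrt{\tilde f}\,\big)+\|f-U_t\tilde f\|_1^2\lesssim\mathcal D(\sqrt f)+\mathsf n.\tag{4.6}$$
*Moreover, for $M=\mathcal T+A^{q^0_{\ell_0}}$ and every admissible $\phi$,*
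$$\big|\langle\partial_t\tilde f,\phi\rangle-\langle\tilde f,M\phi\rangle\big|\lesssim\mathcal D(\sqrt f)+\langle\tilde f,\Gamma(\phi)\rangle+\mathsf n.\tag{4.7}$$

*Proof.* Fix $t$, drop it from the notation, and translate the labels of $\zeta$ so that $0\le v_1t<1$. Let $J_i=[x_{i-10},x_{i+10})$ and $I_i=[x_{i-20},x_{i+20})$. Put
$$g=\sqrt f,\qquad g_i=E_{I_i}g,\qquad f_i=g_i^2,\qquad\phi_i=E_{J_i}\phi.$$
Under $\Pi$, the first three are evaluated at $\eta$, while $\phi$ and $\phi_i$ are evaluated at $\zeta$. By (2.1), $\sum_i\|g-g_i\|^2\lesssim\mathcal D(g)$. Each $f_i\le E_{I_i}f$ is flat. So we may restrict to good configurations and use the two sampling procedures, at a negligible cost.

**Step 1: proof of (4.6).** In backward sampling, the law of $\eta$ outside $I_i$ depends only on $\zeta$ outside $J_i$. Hence
$$\|U^*f_i-E_{J_i}U^*f_i\|_1\le\mathsf n.\tag{4.8}$$
By Minkowski's inequality, $|\sqrt{U^*f}-\sqrt{U^*f_i}|^2\le U^*(g-g_i)^2$. Therefore $\mathcal D_{J_i}(\sqrt{\tilde f})\lesssim\|g-g_i\|^2+\mathsf n$, and we sum over $i$.

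Given a good $\zeta$, the configuration $\eta$ is a function of independent variables indexed by $i$. Resampling the $i$-th variable only rearranges $\eta$ within $I_i$. The Efron–Stein inequality gives $\Pi[(g-\Pi[g\mid\zeta])^2]\lesssim\mathcal D(g)+\mathsf n$. By Cauchy–Schwarz, $\Pi[|f(\eta)-\tilde f(\zeta)|]^2$ obeys the same bound. This proves (4.6).

**Step 2: replacing $f$ by $f_i$.** Write $\approx$ for equality up to the right-hand side of (4.7). Let
$$o_i=|\phi-\phi_i|+\sum_{x,y\in J_i}|\nabla_{x,y}\phi|\lesssim1.$$
Use (4.8), then (2.1) with the configuration outside $J_i$ fixed, and then $f_i\le2f+2(g-g_i)^2$. With (4.5) and (4.6), this gives $\sum_i\Pi[f_io_i^2]\approx0$. Since $|f-f_i|\le2g_i|g-g_i|+(g-g_i)^2$, Cauchy–Schwarz yields
$$\sum_i\Pi\big[|f-f_i|\,o_i\big]\approx0.\tag{4.9}$$
The same holds with $f_{i-1}$ in place of $f$. It also holds when $f-f_i$ is evaluated after a given local move inside $I_i$, since such a move does not change $g_i$.

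Let $L^{(i)}$ and $M^{(i)}$ be the sums of the local terms of $L$ and $M$ over $x_i\le x<x_{i+1}$. Differentiating the weight gives
$$\langle\partial_t\tilde f,\phi\rangle=\sum_i\Pi\big[(L^{(i)*}f+\lambda_if)\,\phi\big]+\mathsf n,$$
$$\lambda_i=-\frac{2v_1(y_i-x_i-m)}m+\vartheta(Q_i-P_i)-\vartheta(P_{i+1}-Q_i).$$
The terms in which the derivative hits a cutoff are negligible by Lemma 4.1.

In forward sampling, $U\phi_i$ is unchanged by the moves of $L^{(i)}$. Moreover, $\phi_i$ is independent of $\lambda_i$, and $\lambda_i$ has negligible mean by (4.3). Thus the $i$-th term above becomes negligible if $\phi$ is replaced by $\phi_i$, and this remains true with $f_i$ in place of $f$. We subtract $\phi_i$, apply (4.9), and add $\phi_i$ back. By Lemma 2.1,
$$\langle\partial_t\tilde f,\phi\rangle\approx\sum_i\Pi\big[f_i\,(\gamma_{x_{i+1}}-\gamma_{x_i}+\lambda_i)\,\phi\big].$$
Similarly, let $\gamma^M_x=\zeta_x+G(\ell_0,n_{[x,x+\ell_0)}(\zeta))$. By (4.9), (4.8) and (4.4),
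$$\langle\tilde f,M\phi\rangle\approx\sum_i\Pi[f_i\,M^{(i)}\phi]\approx\sum_i\Pi\big[f_i\,(\gamma^M_{x_{i+1}}-\gamma^M_{x_i})\,\phi\big].$$

**Step 3: cancellation.** The difference of the last two sums is $\sum_i\Pi[f_i(\delta_{i+1}-\delta_i+\omega_i)\phi]$, where
$$\delta_i=\gamma_{x_i}(\eta)-\vartheta(Q_i-P_i)-\gamma^M_{x_i}(\zeta),$$
$$\omega_i=-\frac{2v_1(y_i-x_i-m)}m+\vartheta(Q_{i+1}-P_{i+1})-\vartheta(P_{i+1}-Q_i).$$
In backward sampling, $\omega_i$ is independent of $f_i$ and has negligible mean by (4.3). So its contribution is negligible. Summation by parts turns the rest into $\sum_i\Pi[(f_{i-1}-f_i)\delta_i\phi]$. By (4.9), we may replace $\phi$ by $\phi_i$ in this sum.

The factor $(f_{i-1}-f_i)\phi_i$ is determined by $\eta$ outside $I_{i-1}\cap I_i$ and $\zeta$ outside $J_i$. Write $u\sim u'$ if $u-u'$ has negligible conditional mean given these data, on good outcomes. It remains to show that $\delta_i\sim0$.

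Resampling $\eta$ between $P_i$ and $P_{i+1}$, and then resampling $z_i$ together with the two adjacent pieces of $\zeta$, shows that
$$\gamma_{x_i}(\eta)\sim G^L(P_{i+1}-P_i)\sim G^L(Q_i-P_i).$$
Resampling $P_i$ together with the two adjacent pieces of $\eta$, and then resampling $\zeta$ within $J_i$, shows that
$$(G^L-\vartheta)(Q_i-P_i)\sim(G^L-\vartheta)(Q_i-Q_{i-1})\sim(G^L-\vartheta)\big(|J_i|,n_{J_i}(\zeta)\big)\sim\gamma^M_{x_i}(\zeta).$$
Here the first relation in the first chain is the definition of $G^L$, and all others follow from (4.3). Hence $\delta_i\sim0$. $\square$

### 4.3. A multi-scale decomposition of the cubic term

We now move the operator $A^{q^0_{\ell_0}}$ to larger and larger scales. For a function $q$ at scale $\ell$, define $q^+$ at scale $2\ell$ by $q^+(n)=\mathbb E\,q(n')$. Here $n'$ is the number of particles in $\ell-1$ given sites out of $2\ell-1$ sites containing $n$ uniformly placed particles.

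**Lemma 4.3.** *For $\ell\le N/16$ and all $\psi,\psi'$,*
$$|\langle\psi',(A^q-A^{q^+})\psi\rangle|\le C\ell^{3/2}\|q\|_\infty\sqrt{\mathcal D(\psi)\mathcal D(\psi')}.$$
*For $N/16<\ell\le N/8$, the same bound holds for $A^q$ itself.*

*Proof.* Let $q(n)=\ell(F(n+1)-F(n))$. Let $F^+(n)$ be the mean of $F(n_1)$, where $n_1$ counts the particles in the first half of a block of $2\ell$ sites with $n$ particles. Adding a particle at a uniformly marked site shows that $q^+(n)=2\ell(F^+(n+1)-F^+(n))$.

In the block $[x,x+2\ell)$, let $\mathcal A=\sum\nabla_{y,z}$, where $y$ runs over the first half and $z$ over the second. Under $\mathcal A$, the number $n_1$ is a birth and death chain with drift $\ell(n-2n_1)$. By monotone coupling, the solution of $\mathcal A\varphi=F(n_1)-F^+(n)$ satisfies $|\nabla_{y,z}\varphi|\le\|q\|_\infty/(2\ell^2)$. The operator
$$B_x\psi=-\tfrac12\sum_{y,z}(\nabla_{y,z}\varphi)\,\nabla_{y,z}\psi$$
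then has $B_x^*1=F(n_1)-F^+(n)$.

Cut the circle into segments $[a,a')$ with lengths in $[\ell,2\ell)$. For each of them, set
$$Y=\sum_{a\le x<a'}(A_x^q-A_x^{q^+})-B_{a'}+B_a.$$
These operators sum to $A^q-A^{q^+}$, and $Y^*1=0$ by (4.4). Each $Y$ acts within an interval $I$ of length at most $4\ell+1$. It is a combination of transpositions whose maximal absolute rates sum to at most $C\|q\|_\infty$. By (2.1),
$$|\langle\psi',Y\psi\rangle|=|\langle\psi'-E_I\psi',Y\psi\rangle|\le C\ell\sqrt{\mathcal D_I(\psi')}\cdot\|q\|_\infty\sqrt{\ell\,\mathcal D_I(\psi)}.$$
Now sum over the segments. For the last claim, argue in the same way with $Y=A^q$ and $I$ the whole circle. $\square$

The next proposition is the main result of this section. For $m\le\Theta\le N$, define
$$\mathcal X_\Theta(\phi)=\sum_\ell\ell^{-5/2}\,1_{\mathcal R_\ell(\Theta)^c}\sum_x\zeta_x(1-\zeta_{x+\ell})\,|\nabla_{x,x+\ell}\phi|,$$
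where $\ell$ runs over the powers of two in $(\ell_0,N/8]$.

**Proposition 4.4.** *In the setting of Proposition 4.2, let $\kappa>0$ be such that $\kappa\phi$ is admissible. Then*
$$\big|\langle\partial_t\tilde f,\phi\rangle-\langle\tilde f,\mathcal T\phi\rangle\big|\lesssim\Theta^3\Big[\kappa^{-1}\big(\mathcal D(\sqrt f)+\mathsf n\big)+\kappa\langle\tilde f,\Gamma(\phi)\rangle+\langle\tilde f,\mathcal X_\Theta(\phi)\rangle\Big].$$
*The implicit exponent does not depend on $\Theta$ or $\kappa$.*

*Proof.* By scaling, we may take $\kappa=1$. By (4.2),
$$q^0_\ell(n)=\sum_dd\,g_d\frac{(n)_{d-1}}{(\ell-1)_{d-1}}-1-\frac{(v_1-v_2)\ell}{\ell-n}+\frac{v_2\ell}{n+1}.$$
Let $u=n/\ell-\rho$. For $|u|\le c_0$, this is a smooth function $W(u,1/\ell)$. By Lemma 2.1, $W(u,0)$ is the left-hand side of (4.1) divided by $p(1-p)$, evaluated at $p=\rho+u$. So $W(u,0)=O(|u|^3)$.

When $n$ is Binomial$(\ell-1,\rho)$, the mean of $q_\ell^0(n)$ is $W(0,0)+O(e^{-c\ell})=O(e^{-c\ell})$. Taylor expansion shows that this mean is also $\ell^{-1}\partial_2W(0,0)+O(\ell^{-3/2})$. Hence $\partial_2W(0,0)=0$, and
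$$|q^0_\ell(n)|\le C(|u|+\ell^{-1/2})^3\qquad\text{for }|u|\le c_0.$$

For powers of two $\ell_0\le\ell\le N/8$, put
$$\theta_\ell=\min(c_0,6\Theta\ell^{-1/2}),\qquad q_\ell=q_\ell^0\,1_{\{|u|\le\theta_\ell\}},\qquad e_{2\ell}=q_\ell^+-q_{2\ell}.$$
Both $q_\ell$ and $e_\ell$ are bounded by $C\Theta^3\ell^{-3/2}$. By (4.3) and Hoeffding's inequality, $e_\ell$ is negligible where $|u|\le\theta_\ell/2$.

The function $\tilde f$ is flat and $\theta_{\ell_0}=c_0$. So we may replace $q^0_{\ell_0}$ by $q_{\ell_0}$ in (4.7). For a good configuration, $|u|>\theta_\ell/2$ is only possible outside $\mathcal R_\ell(\Theta)$. Hence
$$\sum_{\ell>\ell_0}|\langle\tilde f,A^{e_\ell}\phi\rangle|\le C\Theta^3\langle\tilde f,\mathcal X_\Theta(\phi)\rangle+\mathsf n.$$

It remains to treat $R=A^{q_{\ell_0}}-\sum_{\ell>\ell_0}A^{e_\ell}$. This is the sum of the differences $A^{q_\ell}-A^{q_\ell^+}$ and of $A^{q_\ell}$ at the largest scale. Lemma 4.3 gives
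$$|\langle\psi',R\psi\rangle|\le C\Lambda\Theta^3\sqrt{\mathcal D(\psi)\mathcal D(\psi')},$$
also for complex functions. Take $\tilde g=\sqrt{\tilde f}$ and $\psi=\tilde g\,e^{i\phi}$, and compare $\mathrm{Im}\langle\bar\psi,R\psi\rangle$ with $\langle\tilde f,R\phi\rangle$. For a jump from $\zeta$ to $\xi$ with $d=\phi(\xi)-\phi(\zeta)\in[-1,1]$,
$$|\tilde g(\zeta)\tilde g(\xi)\sin d-\tilde g(\zeta)^2d|\le C\big((\tilde g(\xi)-\tilde g(\zeta))^2+\tilde g(\zeta)^2d^2\big)\le C|\psi(\xi)-\psi(\zeta)|^2.$$
The jumps of length $\ell$ in $R$ have rates at most $C\Theta^3\ell^{-5/2}$ in absolute value. So by (2.1), the two quantities differ by at most $C\Theta^3\sum_\ell\ell^{-1/2}\mathcal D(\psi)$. Therefore $|\langle\tilde f,R\phi\rangle|\lesssim\Theta^3\mathcal D(\psi)$.

Finally, (4.5) and (4.6) give $\mathcal D(\psi)\lesssim\mathcal D(\sqrt f)+\langle\tilde f,\Gamma(\phi)\rangle+\mathsf n$. Together with (4.7), this completes the proof. $\square$

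## 5. The upper bound in Theorem 1.1

### 5.1. Strategy for the proof

Suppose that the initial density is at most $e^H$. We first show that the total time spent in configurations which are irregular on scale $\ell$ is $\lesssim H\ell^{3/2}$. We then pick a short time interval which starts in a regular configuration and produces little entropy. On this interval, the system is close to the TASEP in total variation. Proposition 3.3 then improves the bound on the density to $e^{H/2}$, and we iterate.

Proposition 4.4 needs flat solutions, so we discard steep configurations at integer times. Let $f_t$ be the density of $\eta_t$, and assume $\mathrm{Ent}(f_0)\le H$ with $1\le H\le N$. Let $\mathcal G=\mathcal R_{\Lambda^3}(2\Lambda)$ and $p_n=\langle f_n,1_{\mathcal G^c}\rangle$. For $t\in[n,n+1)$, define
$$f_t^\circ=e^{(t-n)L^*}(f_n1_{\mathcal G}),\qquad\tilde f_t=U_t^*f_t^\circ,\qquad\mathcal E(t)=\mathcal D\big(\sqrt{f_t^\circ}\big)+p_n+p_{n+1}.$$
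The functions $f_t^\circ$ are flat, and $f_t^\circ\le f_t$.

**Lemma 5.1.** *We have $\int_0^{N^2}\mathcal E(t)\,dt\lesssim H$.*

*Proof.* In unit time, heights change by at most $\Lambda^2$ w.o.p. So if $\eta_n\notin\mathcal G$, the process stays outside $\mathcal R_{\Lambda^3}(\Lambda)$ during $[n,n+1]$. Proposition 2.2 gives $\sum_{n\le N^2+1}p_n\lesssim H$.

The functions $f_n1_{\mathcal G}$ and $f_n1_{\mathcal G^c}$ have disjoint supports, so their values of $\mathrm{Ent}$ add up to $\mathrm{Ent}(f_n)$. By convexity, at time $n+1$ the corresponding sum is at least $\mathrm{Ent}(f_{n+1})-\mathsf b(p_n)$, where $\mathsf b$ is the binary entropy. By (2.2),
$$c\int_n^{n+1}\mathcal D\big(\sqrt{f^\circ_t}\big)\,dt\le\mathrm{Ent}(f_n)-\mathrm{Ent}(f_{n+1})+\mathsf b(p_n).$$
Sum over $n$ and use $\mathsf b(p)\le C\Lambda^2p+\mathsf n$. $\square$

### 5.2. Regularity at most times

**Proposition 5.2.** *For all powers of two $1\le\ell\le N/K^2$,*
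$$Y(\ell):=\ell^{-3/2}\int_0^{N^2}\langle\tilde f_t,1_{\mathcal R_\ell(\Theta_1)^c}\rangle\,dt\lesssim H.$$

*Proof.* For $\ell$ bounded by any fixed power of $\Lambda$, this follows from Proposition 2.2, because the heights of $\eta$ and $\zeta$ are within $Cm$. For larger $\ell$, we build a Lyapunov function for the TASEP.

Let $\tau=\ell^{3/2}$, $\beta=1/(2K\sqrt\ell)$ and $\epsilon=K\Lambda/\sqrt\ell$. With $V_{x,w}$ from Section 3.2, define
$$Z_0=\sum_{x\in\mathbb Z_N}\sum_{0\le w<N}e^{\beta V_{x,w}},\qquad Z=\frac1\tau\int_0^\tau e^{t/\tau}S_tZ_0\,dt,$$
$$\phi=\log(1+N^{-6}Z),\qquad\bar Z=\frac Z{N^6+Z}.$$
By (3.1), $\phi$ is translation invariant and $4\beta$-Lipschitz for the supremum distance between height functions. In particular, it is admissible. We need four more properties.

**(i)** We have $e^{\beta V}\le Z_0\le N^2e^{\beta V}$ and $\beta\epsilon^2\tau/4=K\Lambda^2/8$. So (3.6) and Lemma 3.1 give $e\,S_\tau Z_0\le N^3+Z_0$. Integration by parts yields $\mathcal TZ\le(N^3-Z)/\tau$, and hence
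$$\mathcal T\phi\le N^{-3}-\bar Z/\tau-c\,\Gamma(\phi).$$

**(ii)** Since $\langle\mathcal TZ\rangle=0$, we have $\langle Z\rangle\le N^3$. Thus $\langle e^\phi\rangle\le2$, and the entropy inequality gives $\langle f_0,\phi\rangle\le H+1$.

**(iii)** Three given clocks are silent during $[0,1]$ with probability $e^{-3}$, so $Z\ge e^{\beta V-3}/\tau$. If $\bar Z<1/2$, then $\beta V\le9\Lambda$, and (3.5) gives $\zeta\in\mathcal R_\ell(\Theta_1)$.

**(iv)** A jump from $y$ to $y+\ell'$ lowers $h_0$ by one on $(y,y+\ell']$. It can change a given value $h_t(x)$ only if this arc contains a fixed maximizer in (3.1). This happens for at most $\ell'$ values of $y$. Each $V_{x,w}$ involves three heights, so
$$\sum_y\zeta_y(1-\zeta_{y+\ell'})|\nabla_{y,y+\ell'}\phi|\le C\beta\ell'\bar Z.$$

Next, we control the effect of the restarts. Let $\hat\phi_n$ equal $U_n\phi$ on good configurations and $\phi$ elsewhere, so that $|\hat\phi_n-\phi|\le Cm$. Then
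$$\langle f_{n+1},\hat\phi_{n+1}\rangle-\langle f_n,\hat\phi_n\rangle=\int_n^{n+1}\langle\partial_t\tilde f_t,\phi\rangle\,dt+\langle f_n1_{\mathcal G^c},\,e^L\hat\phi_{n+1}-\hat\phi_n\rangle+\mathsf n.$$
The second term on the right is $\lesssim p_n$ in absolute value, since heights move by at most $\Lambda^2$ in unit time w.o.p. Summing over $n$, and using $\phi\ge0$, (ii) and Lemma 5.1, we obtain
$$-\int_0^{N^2}\langle\partial_t\tilde f_t,\phi\rangle\,dt\lesssim H.$$

Apply Proposition 4.4 with $\Theta=\Theta_1$. Choose $\kappa$ to be a negative power of $\Lambda$, so small that the term $c\,\Gamma(\phi)$ in (i) absorbs the error involving $\Gamma(\phi)$. With (iv) and Lemma 5.1,
$$\frac1\tau\int_0^{N^2}\langle\tilde f_t,\bar Z\rangle\,dt\lesssim H+\beta\sum_{\ell'}\ell'^{-3/2}\int_0^{N^2}\langle\tilde f_t,\bar Z\,1_{\mathcal R_{\ell'}(\Theta_1)^c}\rangle\,dt.$$
If $\ell$ exceeds a large power of $\Lambda$, the terms with $\ell'\ge\ell$ can be absorbed into the left-hand side. By (iii),
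$$Y(\ell)\lesssim H+\ell^{-1/2}\sum_{\ell'<\ell}Y(\ell').$$
The sum has $O(\Lambda)$ terms, so the claim follows by induction on $\ell$. $\square$

### 5.3. Comparison in total variation

**Proposition 5.3.** *Let $\ell_1\le N/K^2$ be a power of two and $5\Lambda\Theta_1\le\Theta\le N$. Let $s\ge1$ and $T\ge N^{3/2}$ satisfy $T+s\le N^2$. Then there are a time $t\le T+s$ and a function $\nu\ge0$, supported on $\mathcal R^*_{\ell_1}$ and of mass at most $1+\mathsf n$, such that*
$$\|f_t-U_tS_s^*\nu\|_1\le C\Lambda^{-2}+\Lambda^C\Big[\frac{\ell_1^{3/2}H}T+\frac{\Theta^6sH}T+\frac{sN}{\Theta^2\ell_1^{5/2}}\Big].\tag{5.1}$$

*Proof.* By Lemma 5.1, Proposition 5.2 and Markov's inequality, there is a $t_0\in[1,T]$ such that, with $t=t_0+s$,
$$\langle\tilde f_{t_0},1_{(\mathcal R^*_{\ell_1})^c}\rangle\lesssim\frac{\ell_1^{3/2}H}T,\qquad\int_{t_0-1}^t\mathcal E\lesssim\frac{sH}T,\qquad\mathcal E(t)\lesssim\frac HT.$$
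Set $\nu=\tilde f_{t_0}1_{\mathcal R^*_{\ell_1}}$. Let $\mathcal R'$ be the intersection of the sets $\mathcal R_\ell(4\Lambda\Theta_1)$ over powers of two $\ell\le\ell_1$.

Fix $B\subseteq\Omega_{N,k}$. For $t_0\le u\le t$, let $\phi_u(\zeta)$ be the probability that the TASEP started from $\zeta$ stays in $\mathcal R'$ for time $t-u$ and ends in $B$. Then
$$(\partial_u+\mathcal T)\phi_u\ge0,\qquad(\partial_u+\mathcal T)\phi_u^2\ge\Gamma(\phi_u).$$
By Lemma 3.2, $\phi_{t_0}\ge S_s1_B-\mathsf n$ on $\mathcal R^*_{\ell_1}$.

If some $\nabla_{x,y}\phi_u(\zeta)$ is non-zero, then $\zeta$ is within one transposition of $\mathcal R'$. In that case, $\zeta\in\mathcal R_\ell(\Theta)$ for all powers of two $\ell\le\ell_1\Theta^2/(5\Lambda\Theta_1)^2$. Therefore
$$\Theta^3\big(\mathcal X_\Theta(\phi_u)+\mathcal X_\Theta(\phi_u^2)\big)\lesssim N\Theta^{-2}\ell_1^{-5/2}.$$

Apply Proposition 4.4 to $\phi_u$ and to $\phi_u^2$. Take $\kappa=\Lambda^{-C}\Theta^{-3}$, so that the coefficient of $\Gamma$ is at most $\Lambda^{-2}$. At an integer time $n$, the function $\tilde f$ jumps by at most $2(p_{n-1}+p_n)$ in $L^1$. These jumps and the error terms not involving $\Gamma$ add up to at most some
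$$\delta\lesssim\Theta^6sH/T+sN\Theta^{-2}\ell_1^{-5/2}.$$

Let $\mathcal Q=\int_{t_0}^t\langle\tilde f_u,\Gamma(\phi_u)\rangle\,du$. Since $\Gamma(\phi_u^2)\le4\Gamma(\phi_u)$, the estimate for $\phi_u^2$ gives $\mathcal Q\le2+\delta+4\Lambda^{-2}\mathcal Q$. Hence $\mathcal Q\le4+2\delta$. The estimate for $\phi_u$ then gives
$$\langle\tilde f_t,1_B\rangle\ge\langle S_s^*\nu,1_B\rangle-2\delta-5\Lambda^{-2}.$$
This holds for every $B$, and $1-\langle\nu\rangle\lesssim\ell_1^{3/2}H/T+sH/T$. So $\|\tilde f_t-S_s^*\nu\|_1$ is bounded by the right-hand side of (5.1).

Finally, $\|f_t-f_t^\circ\|_1\le\mathcal E(t)$, and (4.6) gives $\|f_t^\circ-U_t\tilde f_t\|_1\lesssim\sqrt{H/T}\le N^{-1/4}$. $\square$

### 5.4. Iterating the bound on the density

*Proof of the upper bound in Theorem 1.1.* Let $H_*$ be a large power of $\Lambda$. Suppose that $f_0\le e^H$ with $H_*\le H\le N$.

Let $\ell$ be the smallest power of two above $4\Lambda^{C_1}N/H$, and let $\ell_1$ be the smallest power of two above $NH^{-2/3}$. For large $H_*$, we have $\Lambda^{C_1}\le\ell\le\ell_1\le N\Lambda^{-C_1}$. Apply Proposition 5.3 with
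$$s=\ell^{3/2},\qquad\Theta=H^{1/12}\Lambda^{A},\qquad T=N^{3/2}\Lambda^{A'}.$$
The powers of $H$ and $N$ cancel in all three terms in the bracket of (5.1). Indeed,
$$\frac{\ell_1^{3/2}H}T\lesssim\Lambda^{-A'},\qquad\frac{\Theta^6sH}T\lesssim\Lambda^{6A-A'},\qquad\frac{sN}{\Theta^2\ell_1^{5/2}}\lesssim H^{-\frac32-\frac16+\frac53}\Lambda^{-2A}=\Lambda^{-2A},$$
with exponents which do not depend on $A$ and $A'$. Choose first $A$ and then $A'$ large. The right-hand side of (5.1) is then at most $C\Lambda^{-2}$.

By Proposition 3.3, $S_s^*\nu$ is within negligible $L^1$-distance of a non-negative function bounded by $2e^{H/4}$. Also, $U_t$ increases $L^1$ and supremum norms by at most a factor two. So at some time $t\lesssim N^{3/2}$, the density $f_t$ is within $C\Lambda^{-2}$ of a probability density bounded by $e^{H/2}$.

Every initial state has density at most $e^N$. We repeat the above step $O(\Lambda)$ times, each time restarting from the approximating density. The semigroup contracts $L^1$, so the errors add up to $O(\Lambda^{-1})$. We may therefore assume that $f_0\le e^{H_*}$.

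Apply Proposition 5.3 once more, with $H=H_*$, $s=N^{3/2}\Lambda$, and $\ell_1$ the largest power of two below $N/K^2$. Choose first $\Theta$ and then $T/N^{3/2}$ to be large powers of $\Lambda$, so that the right-hand side of (5.1) tends to zero.

By [22, Theorem 1.1], the $1/4$-mixing time of the TASEP is at most $CN^{3/2}$ for $k/N\in\mathcal K$. Hence $\|S_s^*\nu-\langle\nu\rangle\|_1\to0$. Since $\mu$ is w.o.p. supported on good configurations, $\|U_t1-1\|_1$ is negligible. Thus $f_t$ is within $o(1)$ of a constant in $L^1$, and so $\|f_t-1\|_1\to0$ at a time $t\lesssim N^{3/2}$. $\square$

## 6. The lower bound in Theorem 1.1

We use the oscillation $\mathrm{osc}(h)=\max h-\min h$ as a distinguishing statistic. It changes slowly under the TASEP by (3.7), and Proposition 4.4 transfers this property to our system.

*Proof of the lower bound in Theorem 1.1.* Fix $\varepsilon\in(0,1)$. Under $\mu$, the height function scaled by $\sqrt N$ converges to a multiple of a Brownian bridge. So we can choose $a\ge1$ with
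$$\mu\big(\mathrm{osc}\ge(a-1)\sqrt N\big)\le(1-\varepsilon)/2,$$
while the event $\{\mathrm{osc}\ge(a+2)\sqrt N\}$ has probability bounded away from zero. Let $f_0$ be the density of $\mu$ conditioned on the latter event.

Then $f_t$ is bounded by a constant depending on $a$, and so it is flat at all times. The same bound, up to a factor two, holds for $\tilde f_t=U_t^*f_t$. By (2.2), $\int_0^\infty\mathcal D(\sqrt{f_t})\,dt$ is bounded. By Hoeffding's inequality, $\mu(\mathcal R_\ell(\Theta_1)^c)$ is negligible for every $\ell$. So the terms $\langle\tilde f_t,\mathcal X_{\Theta_1}\rangle$ below are negligible.

Let $A$ be large, let $\ell$ be the largest power of two below $N\Lambda^{-A}$, and put $s=\ell^{3/2}$. Define
$$\varphi=\min\big\{1,(\mathrm{osc}/\sqrt N-a)_+\big\},\qquad\phi_t=S_{s-t}\varphi.$$
By (3.7), the stationary TASEP satisfies $|\varphi(\zeta_s)-\varphi(\zeta_0)|\le\delta$ w.o.p., where $\delta=\Lambda^{C-A/2}$. Hence
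$$\int_0^s\langle\Gamma(\phi_t)\rangle\,dt=\mathbb E\,\mathrm{Var}\big(\varphi(\zeta_s)\mid\zeta_0\big)\le2\delta^2.$$
By (3.1), a transposition changes $\phi_t$ by at most $2/\sqrt N$, so $\phi_t/\delta$ is admissible. Proposition 4.4 with $\Theta=\Theta_1$ and $\kappa=1/\delta$ gives
$$\big|\langle\tilde f_s,\varphi\rangle-\langle\tilde f_0,S_s\varphi\rangle\big|\lesssim\delta.$$
For large $A$, the left-hand side therefore tends to zero.

In every triple, the oscillations of $\eta$ and $\zeta$ differ by at most $Cm$. So $\varphi=1$ on the support of $\tilde f_0$, and $\langle\tilde f_0,S_s\varphi\rangle\to1$. It follows that $\langle\tilde f_s,\varphi\rangle\to1$, and thus
$$\mathbb P\big(\mathrm{osc}(h_s)\ge(a-1)\sqrt N\big)\to1$$
for our system started from $f_0$. By convexity, some deterministic initial state is at total variation distance more than $\varepsilon$ from $\mu$ at time $s\ge cN^{3/2}\Lambda^{-3A/2}$. $\square$
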